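\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\def\l{\langle}
\def\r{\rangle}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\B{{\mathcal B}}
\def\la{\lambda}
\def\de{\delta}
\def\ep{\varepsilon}
\def\Var{{\rm Var}}
\def\Cov{{\rm Cov}}
\def\diam{{\rm diam}\,}
\def\dist{{\rm dist}}
\def\vol{{\rm vol}}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\newenvironment{proof}{\par\medskip\noindent{\bf Proof}\ }{\qed}
\newenvironment{remark}{\par\medskip\refstepcounter{proposition}%
\noindent{\bf Remark~\theproposition}\ }{\par\medskip}
\newcommand{\proofof}[1]{\par\bigskip\noindent{\large\bf Proof of #1}\par\nopagebreak\smallskip}

\begin{document}

\title{Fractal Properties and Mass Distribution of Multidimensional Burgers Turbulence}
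\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inviscid Burgers equation with a random initial potential is a basic model in turbulence and cosmology. For Gaussian initial velocities with scaling exponent $h$, its small-scale structure was predicted in the early 1990s, but proofs have been confined to one dimension. In this paper we use the test functions with which Xue and Xiao bound prediction errors to estimate the probability that a Gaussian field has several near-maximizers. This lets us treat every dimension $N$ and every $h\in(-1,1)$. We prove that the regular Lagrangian points have Hausdorff dimension $N\max\{h,0\}$, that all the mass is carried by countably many points, and that the number per unit volume of points with mass in $[m,2m]$ has exact order $m^{-h}(\log 1/m)^{N-1}$ as $m\to0$. Thus the exponent predicted by Vergassola, Dubrulle, Frisch and Noullez (1994) is correct, while a pure power law holds only for $N=1$.
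\end{abstract}

{\sc Running head}: Multidimensional Burgers Turbulence.\\

{\sc 2020 AMS Classification numbers}: 60G15, 60G60, 35Q35, 35R60, 28A80, 85A40.\\

{\sc Key words}: Burgers turbulence, adhesion model, Gaussian random fields, prediction error, near-maximizers, Hausdorff dimension, mass function.

\section{Introduction}

The Burgers equation
\begin{equation}\label{Eq:B}
\partial_tu+\l u,\nabla\r u=\ep\Delta u,\qquad u(\cdot,0)=-\nabla X,
\end{equation}
with a random potential $X=\{X(q),q\in\R^N\}$, appears in turbulence, nonlinear acoustics, interface growth and cosmology. In the limit $\ep\to0$, particles keep their initial velocities until they enter a shock. This is the basis of the adhesion model of Gurbatov, Saichev and Shandarin (1989) for the large-scale structure of the universe. Two central questions are the size of the set of \emph{regular points}, the particles which have not yet been absorbed, and the \emph{mass function}, which counts the clumps of a given mass. Frisch and Bec (2001) and Bec and Khanin (2007) survey the subject.

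The classical initial velocities are Gaussian and scale invariant with an exponent $h\in(-1,1)$. For $N=1$ and Brownian velocity ($h=1/2$), Sinai (1992) proved that the regular points have dimension $1/2$, and Bertoin (1998) described the shocks completely. White noise ($h=-1/2$) is also solvable [see Groeneboom (1989), Avellaneda and E (1995), Frachebourg and Martin (2000)]. These works rely on the Markov property. For fractional Brownian velocity, Sinai (1992) and She, Aurell and Frisch (1992) conjectured that the dimension is $h$. Handa (1993) obtained the lower bound, and Molchan (2017) completed the proof.

Much less is known for $N\ge2$, the case of interest in cosmology. From simulations and scaling arguments, Vergassola, Dubrulle, Frisch and Noullez (1994) predicted that the Lagrangian map is again a devil's staircase, and that the number of clumps with mass of order $m$ behaves like $m^{-h}$ for small $m$, whatever the dimension. Valageas and Bernardeau (2011) gave further numerical evidence in the plane. They also studied sums of one-dimensional potentials, for which the problem factorizes and logarithmic factors appear. To our knowledge, none of the predictions has been proved for the isotropic model in any dimension $N\ge2$.

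In this paper we determine the dimension of the regular points, prove that the mass distribution is purely atomic, and find the order of the mass function up to constant factors, for all $N\ge1$ and $-1<h<1$. As far as we know, the last result is new even for $N=1$ when $h\ne\pm1/2$.

Our starting point is the proof of Theorem 3.1 in Xue and Xiao (2011). They bound a prediction error from below by means of a rescaled, compactly supported test function, and their argument remains valid for differentiable fields. We use the same function as a Cameron--Martin shift, which raises or lowers the field in one small cube at bounded cost and changes nothing elsewhere. Such shifts were used by Molchan (1999, 2017) in the study of persistence probabilities, and the averaging over one coordinate in Lemma \ref{Le:W} goes back to Wegner (1981). Our additions are a recursion over scales, which loses no logarithmic factor, and an induction over spanning trees, which handles many near-maximizers at unrelated distances. For other recent work on Gaussian processes near their maximum, see M\"onch (2026) and Ota (2026).

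Section 2 introduces the model. Section 3 contains the estimates for near-maximizers. Section 4 treats the regular points and the structure of the shocks, and Section 5 the mass function. In Section 6 we specialize to self-similar and Mat\'ern potentials. The proofs are collected in Section 7.

The following notation is used throughout. We write $|\cdot|$ and $\l\cdot,\cdot\r$ for the Euclidean norm and inner product, $e_1,\ldots,e_N$ for the standard basis, and $\vol$ for Lebesgue measure. \emph{Distances, diameters and edge lengths refer to the maximum norm} $|\cdot|_\infty$, and $D^r=\{q:\dist(q,D)<r\}$. Cubes are closed and parallel to the axes, and $aB$ is the cube concentric with $B$ and $a$ times as wide. The cubes of side $r$ in the grid $r{\mathbb Z}^N$ form the family $\B_r$, and $\B_r(D)$ consists of those which meet $D$. The letters $c$ and $C$ denote positive finite constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$.

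\section{Burgers turbulence with Gaussian initial potential}

Let $f$ be an even nonnegative function on $\R^N$, and let $W$ be a centered complex Gaussian random measure with control measure $f(\la)d\la$ and $W(-A)=\overline{W(A)}$. We assume that, up to the addition of a random affine function,
\begin{equation}\label{Eq:X}
X(q)=\int_{\R^N}\Big(e^{i\l q,\la\r}-(1+i\l q,\la\r){\bf 1}_{\{|\la|\le1\}}\Big)W(d\la),
\end{equation}
and that the spectral density $f$ satisfies the following condition.
\begin{itemize}
\item[(C)] There are constants $H\in(0,2)$ and $c_1,c_2>0$ such that
\[
\frac{c_1}{(1+|\la|)^{N+2H}}\le f(\la)\le\frac{c_2}{|\la|^{N+2H}},\qquad\la\ne0.
\]
\end{itemize}
The scaling exponent of the velocity is $h=H-1$. The self-similar model is $f(\la)=|\la|^{-N-2H}$.

\begin{proposition}\label{Pr:dec}
Up to a random affine function, $X$ has the law of $Y+G$, where $Y$ and $G$ are independent centered Gaussian fields, $Y$ is continuous and stationary with spectral density $f_0\asymp(1+|\la|)^{-N-2H}$, and $G$ is smooth with a stationary Hessian that has a spectral density. For $X=Y+G$ and every $\ep>0$, the variable $\Xi_\ep=\sup_q(|X(q)|-\ep|q|^2)$ has finite moments of all orders. If $H>1$, then $\nabla X$ is locally H\"older continuous of every order less than $H-1$.
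\end{proposition}

For $t>0$ and $x\in\R^N$, let
\[
\Gamma_t(x)=\mathop{\rm argmax}_{q\in\R^N}\Big\{X(q)-\frac{|q-x|^2}{2t}\Big\}.
\]
By the Hopf--Lax formula, the inviscid limit of (\ref{Eq:B}) is $u(x,t)=(x-q)/t$ whenever $\Gamma_t(x)=\{q\}$. This also defines the model for $H\le1$, when $\nabla X$ is only a distribution. The set of \emph{regular points} and the \emph{mass distribution} at time $t$ are
\[
{\mathcal R}_t=\bigcup_{x\in\R^N}\Gamma_t(x),\qquad
\mu_t(A)=\vol\Big(\bigcup_{x\in A}{\rm conv}\,\Gamma_t(x)\Big).
\]
We call ${\rm conv}\,\Gamma_t(x)$ the \emph{cell} of $x$. If its volume $\mu_t\{x\}$ is positive, $x$ is a \emph{node} and $\mu_t\{x\}$ is its \emph{mass}.

Adding an affine function to $X$ only translates the variable $x$, so we take $X=Y+G$ from now on. Since $tX$ also satisfies (C), we set $t=1$ and drop the subscript unless time plays a role. Put
\[
Z_x(q)=X(q)-\tfrac12|q-x|^2 .
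\]
From $\max Z_x\ge X(x)$ we get, for $0<\ep\le1/8$,
\begin{equation}\label{Eq:loc}
\max Z_x-Z_x(q)\ge\tfrac14|q-x|^2-3\ep|x|^2-2\Xi_\ep .
\end{equation}
In particular $\Gamma$ maps bounded sets to bounded sets, and
\begin{equation}\label{Eq:sub}
\max_{q\in\Gamma(x)}|q-x|=o(|x|)\qquad\hbox{as }|x|\to\infty.
\end{equation}
The function $\Phi(x)=\max Z_x+|x|^2/2$ is convex and superlinear. Its subdifferential at $x$ is the cell of $x$, and
\begin{equation}\label{Eq:exp}
\Phi(x+y)=\Phi(x)+\max_{q\in\Gamma(x)}\l y,q\r+o(|y|)\qquad\hbox{as }y\to0
\end{equation}
[cf. Hiriart-Urruty and Lemar\'echal (2001, Chapter D)]. Hence the cells cover $\R^N$ and have disjoint interiors, and $\mu$ is the Monge--Amp\`ere measure of $\Phi$.

\begin{remark}
This definition of mass through convex hulls is the one used by Vergassola \emph{et al.} (1994) and by Valageas and Bernardeau (2011). For $N\ge2$ it differs from the one obtained by adding a continuity equation to (\ref{Eq:B}) before letting $\ep\to0$ [see Bernardeau and Valageas (2010)]. We do not study the latter. The set ${\mathcal R}_t$ does not depend on this choice.
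\end{remark}

\section{Prediction error and near-maximizers}

Let $\mathcal H$ be the reproducing kernel Hilbert space of $Y$, with norm $\|\cdot\|$. For $\phi\in\mathcal H$, let $\xi(\phi)$ be the variable in the closed linear span of $Y$ with $\E[\xi(\phi)Y(q)]=\phi(q)$. Its variance is $\|\phi\|^2$. For an open set $U$, the prediction error
\[
Y_U(q)=Y(q)-\E\big(Y(q)\,\big|\,Y(p),\ p\notin U\big)
\]
is a Gaussian field which vanishes off $U$. It has a continuous version, because its increments have no larger variance than those of $Y$. Note that $Y_{\R^N}=Y$.

We call $Z$ a \emph{$U$-field} if $Z=Y_U+g$ for a deterministic continuous function $g$. Given $G$, each $Z_x$ is an $\R^N$-field. Two facts will be used repeatedly.
\begin{itemize}
\item If $U'\subset U$, then $Y_{U'}$ is independent of $Y_U-Y_{U'}$. Conditioning on the latter turns a $U$-field into a $U'$-field and freezes its values off $U'$.
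\item If $\phi\in\mathcal H$ vanishes off $U$, then $\xi(\phi)$ lies in the closed span of $Y_U$. So every $U$-field obeys the Cameron--Martin formula
\begin{equation}\label{Eq:CM}
\P(Z+\phi\in{\mathcal A})=\E\big[e^{\xi(\phi)-\|\phi\|^2/2};\,Z\in{\mathcal A}\big].
\end{equation}
\end{itemize}

For $0<R\le1$, an \emph{$(n,R)$-set} is a nonempty compact subset of a union of $n$ cubes of side $R$. In this section, constants depend only on $N$, the constants in (C), and the parameters $n,k,L$ below. They do not depend on $D$, $R$, $U$ or $g$. Part (i) of the next lemma is the test function of Xue and Xiao (2011).

\begin{lemma}\label{Le:bump}
Let $D$ be an $(n,R)$-set.\\
{\rm (i)} There is $\psi_D\in\mathcal H$, supported in $D^{R/2}$, such that $0\le\psi_D\le R^H$, $\psi_D=R^H$ on $D$, and $\|\psi_D\|\le C$.\\
{\rm (ii)} If $U=D^{2R}$, then $\Var\,Y_U(q)\le CR^{2H}$ for all $q$.
\end{lemma}

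A cube $B$ of side $r\le1$ is regarded as a $(1,r)$-set, so that $\psi_B$ is supported in $B^*=B^{r/2}$. For a continuous function $Z$ and a compact set $D$, write
\[
M(D)=\max_DZ,\qquad S_\de(D)=\{q\in D:Z(q)\ge M(D)-\de\}.
\]

\begin{theorem}\label{Th:one}
Let $D$ be an $(n,R)$-set, let $Z$ be a $U$-field with $U\supset D^{2R}$, and let $0<r\le R$. Almost surely $Z$ has a unique maximizer $q^*$ on $D$, and the following hold.\\
{\rm (i)} $\P(\diam S_\de(D)>4r)\le C\de r^{-H}$ for all $\de>0$.\\
{\rm (ii)} For each $B\in\B_r(D)$, let $\phi_B\in\mathcal H$ vanish off $U$ and satisfy $\|\phi_B\|\le L$ and $|\phi_B|\le r^H$. Then
\[
\sum_{B\in\B_r(D)}\P\big(q^*\in B^*,\ |\xi(\phi_B)|>v\big)\le Ce^{-5v},\qquad v\ge0.
\]
{\rm (iii)} With $p=1+H/(4N)$, we have $\E V_r^p\le C$, where
\[
V_r=\sum_{B\in\B_r(D)}\exp\Big(-\frac{M(D)-M(D\cap B)}{r^H}\Big).
\]
\end{theorem}

To describe several near-maximizers, we say that a set of $k+1$ points has \emph{type} ${\bf r}=(r_1,\ldots,r_k)$, where $r_1\ge\cdots\ge r_k$, if the edge lengths of one of its minimal spanning trees, rounded down to the set $\{1,\frac12,\frac14,\ldots\}$, are $r_1,\ldots,r_k$. A single point has the empty type. A Borel functional $\Theta:C(\R^N)\to\R$ is called \emph{$L$-Lipschitz} if $|\Theta(z+\phi)-\Theta(z)|\le L\sup|\phi|$ for all $z$ and all compactly supported continuous $\phi$. We abbreviate $\Theta(Z)$ to $\Theta$. The main estimate of this section is the following.

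\begin{theorem}\label{Th:many}
Let $D$ be an $(n,1)$-set, $Z$ an $\R^N$-field, and $\Theta$ an $L$-Lipschitz functional. For every $k\ge1$, every type ${\bf r}=(r_1,\ldots,r_k)$ and $0<\de\le r_k^H/2$,
\begin{equation}\label{Eq:many}
\E\big[e^\Theta;\ S_\de(D)\hbox{ contains a set of type }{\bf r}\big]\le C\,\E e^\Theta\prod_{i=1}^k\frac{\de}{r_i^H}.
\end{equation}
Consequently, for all $\de>0$ and $0<\ell\le1$,
\begin{equation}\label{Eq:sep}
\P\big(S_\de(D)\hbox{ contains $k+1$ points at mutual distances}\ge\ell\big)\le C(\de\ell^{-H})^k.
\end{equation}
\end{theorem}

Each edge thus costs one factor $\de/r_i^H$, and there is no loss for the number of possible positions of the points.

\section{Fractal properties of Burgers turbulence}

From here on $X$ satisfies Condition (C). We write $\dim_{\rm H}$ and $\dim_{\rm P}$ for Hausdorff and packing dimension.

\begin{theorem}\label{Th:dim}
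With probability 1, for all $t>0$,
\[
\dim_{\rm H}{\mathcal R}_t=\dim_{\rm P}{\mathcal R}_t=N\max\{H-1,0\}.
\]
\end{theorem}

For $N=1$ and fractional Brownian velocity this is the theorem of Molchan (2017). The lower bound follows by the argument of Handa (1993) in every dimension, so the new part is the upper bound.

When $N\ge2$, the shocks include sheets and filaments as well as points, and any of these could in principle carry mass. The next theorem shows that only the points do.

\begin{theorem}\label{Th:atom}
With probability 1 the following statements hold.\\
{\rm (i)} For every $x$, the set $\Gamma(x)$ has at most $N+1$ points. In particular, the cell of each node $x$ is a simplex with vertex set $\Gamma(x)$.\\
{\rm (ii)} The cells of the nodes cover $\R^N$ up to a null set. That is, $\mu$ is purely atomic.
\end{theorem}

Thus the Lagrangian map, which sends the cell of $x$ to $x$, is locally constant on an open set of full measure. This is the devil's staircase mentioned in the Introduction.

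\section{The mass function}

The \emph{mass function} is the measure $\Pi$ on $(0,\infty)$ given by
\begin{equation}\label{Eq:Pi}
\Pi(J)=\frac1{N+1}\,\E\sum_{x:\ \mu\{x\}\in J}\#\big(\Gamma(x)\cap[0,1)^N\big).
\end{equation}
It counts nodes per unit volume in the following sense.

\begin{proposition}\label{Pr:erg}
For every Borel set $J\subset(0,\infty)$, with probability 1,
\[
\lim_{T\to\infty}(2T)^{-N}\#\big\{x\in[-T,T]^N:\mu\{x\}\in J\big\}=\Pi(J).
\]
\end{proposition}

Our main result is the following.

\begin{theorem}\label{Th:mass}
There are constants $c_3,c_4,m_0>0$ such that, for all $0<m\le m_0$,
\begin{equation}\label{Eq:mass}
c_3\,m^{1-H}\Big(\log\frac1m\Big)^{N-1}\le\Pi([m,2m])\le c_4\,m^{1-H}\Big(\log\frac1m\Big)^{N-1}.
\end{equation}
\end{theorem}

The proof shows where the logarithm comes from. Cells spanned by nearly orthogonal edges of lengths $r_1,\ldots,r_N$ have mass of order $r_1\cdots r_N$, and they occur with density of order $(r_1\cdots r_N)^{1-H}$. Both quantities depend only on the product. So the dyadic shapes with a given mass contribute comparable amounts, and their number is of order $(\log1/m)^{N-1}$.

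\begin{corollary}\label{Co:cum}
{\rm (i)} If $1<H<2$, then $\Pi([m,\infty))\asymp m^{1-H}(\log1/m)^{N-1}$ as $m\to0$.\\
{\rm (ii)} If $H=1$, then $\Pi([m,\infty))\asymp(\log1/m)^N$ as $m\to0$.\\
{\rm (iii)} If $0<H<1$, then $\Pi$ is finite, and with probability 1 every bounded set contains only finitely many nodes and finitely many regular points.
\end{corollary}

We do not know whether $\Pi([m,2m])\,m^{H-1}(\log1/m)^{1-N}$ has a limit in general.

\section{Applications to some Gaussian models}

\subsection{Self-similar potentials}

Let $f(\la)=|\la|^{-N-2H}$. For $H<1$ the potential is a fractional Brownian field. For $H>1$ the initial velocity is a curl-free fractional Brownian vector field of index $H-1$. Denote the mass function at time $t$ by $\Pi_t$, and put $\ell_t=t^{1/(2-H)}$.

\begin{proposition}
Uniformly in $t>0$ and $0<m\le m_0\ell_t^N$,
\[
\Pi_t([m,2m])\asymp t^{-N}m^{1-H}\big(\log(\ell_t^N/m)\big)^{N-1}.
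\]
\end{proposition}

\begin{proof}
Up to affine functions, $tX(\ell_t\,\cdot)$ has the law of $\ell_t^2X$. Hence $\Pi_t(J)=\ell_t^{-N}\Pi_1(\ell_t^{-N}J)$, and Theorem \ref{Th:mass} applies.
\end{proof}

For $N=1$ we recover the known orders $m^{-1/2}$ for Brownian velocity and $m^{1/2}$ for white noise. In cosmology $N=3$, and the initial density fluctuation, which is proportional to $\Delta X$, has spectrum $|\la|^s$ with $s=1-2H\in(-3,1)$. The number of nodes per octave of mass is then of order $m^{(s+1)/2}\log^2(1/m)$. The formula of Press and Schechter (1974) would give $m^{(s-3)/6}$, so it does not describe the small masses in this model.

\subsection{Stationary potentials}

The Mat\'ern density $f(\la)=(a^2+|\la|^2)^{-\nu-N/2}$, with $a>0$ and $0<\nu<2$, satisfies (C) with $H=\nu$. So the regular points have dimension $N(\nu-1)$ for $1\le\nu<2$ and form a locally finite set for $\nu<1$. In both cases $\mu_t$ is almost surely purely atomic at any given time $t>0$, however small.

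\section{Proofs}

The standard facts about Gaussian measures used below can be found in Bogachev (1998).

\proofof{Proposition \ref{Pr:dec}}

Let $f_0=\min\{f,c_2\}$. Then $f_0\asymp(1+|\la|)^{-N-2H}$, and $f-f_0$ vanishes for $|\la|\ge1$. Take independent $W_0$ and $W_1$ with control densities $f_0$ and $f-f_0$, and set
\[
Y(q)=\int e^{i\l q,\la\r}W_0(d\la),\qquad G(q)=\int\big(e^{i\l q,\la\r}-1-i\l q,\la\r\big)W_1(d\la).
\]
With $W=W_0+W_1$, the field (\ref{Eq:X}) differs from $Y+G$ by an affine function. Since $|\la|^4(f-f_0)$ is integrable and has compact support, $G$ has the stated properties. We have $\E(Y(p)-Y(q))^2\le C|p-q|^H$, so $Y$ has a continuous version. If $H>1$, then $Y$ is continuously differentiable [Xue and Xiao (2011, Theorem 4.8)], and $\E|\nabla Y(p)-\nabla Y(q)|^2\le C_\alpha|p-q|^{2\alpha}$ for $0<\alpha<H-1$. Kolmogorov's theorem gives the H\"older continuity.

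Fix $\gamma$ with $\max\{H,1\}<\gamma<2$. The bounds $|e^{i\theta}-1-i\theta|\le2|\theta|^\gamma$ and $|e^{i\theta}-1|\le2|\theta|^{\gamma-1}$ give $\Var\,G(q)+\E|\nabla G(q)|^2\le C(1+|q|)^{2\gamma}$. Let $A\in\B_1$ be at distance $d$ from the origin. By the inequalities of Dudley and Borell, $\E\sup_A|X|^b\le C_b(1+d)^{\gamma b}$ for all $b\ge1$. Hence, for $d\ge1$ and $b>a\ge1$,
\[
\E\big(\sup\nolimits_A|X|-\ep d^2\big)_+^a\le C\,d^{\,\gamma b-2(b-a)}.
\]
For large $b$ this is summable over $A$. Therefore $\E\,\Xi_\ep^a<\infty$. \qed

\proofof{Lemma \ref{Le:bump}}

Let $\psi_D$ be the convolution of $R^H{\bf 1}_{D^{R/4}}$ with a fixed smooth probability density, rescaled to have support in $[-R/8,R/8]^N$. Only the norm bound needs proof. The derivatives of order $j$ are at most $C_jR^{H-j}$, and the support has volume at most $n(2R)^N$. By Plancherel's theorem,
\[
\|\psi_D\|^2=\frac1{(2\pi)^{2N}}\int\frac{|\widehat\psi_D|^2}{f_0}\,d\la
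\le\frac{C}{R^{N+2H}}\int|\widehat\psi_D|^2(1+R^2|\la|^2)^{N+2}d\la\le C.
\]

For (ii), define the second difference
\begin{equation}\label{Eq:box}
\Box_yz(q)=2z(q)-z(q+y)-z(q-y).
\end{equation}
Since $\vol(U)\le n(5R)^N$, for each $q$ there is $y$ with $|y|\le CR$ and $q\pm y\notin U$. As $0<H<2$,
\[
\Var\,Y_U(q)\le\Var\,\Box_yY(q)\le C\int\frac{\min\{1,|y||\la|\}^4}{|\la|^{N+2H}}\,d\la\le CR^{2H}.
\]
This proves the lemma. \qed

\proofof{Theorem \ref{Th:one}}

A continuous Gaussian process on a compact metric space has almost surely a unique maximizer if its increments between distinct points have positive variance [Kim and Pollard (1990, Lemma 2.6)]. This holds here, because any two points of $D$ are separated by some $\psi_B$ supported in $U$.

Write $S_\de=S_\de(D)$ and $\xi_B=\xi(\psi_B)$. Sums over $B$ run over $\B_r(D)$, which has at most $C(R/r)^N$ members. Each $B^*$ lies in $U$, and each point lies in at most $2^N$ of these sets. Define
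\[
\Lambda(r)=\sum_B\E\big[1+|\xi_B|;\,q^*\in B^*\big],\qquad\overline\Lambda(r)=\sup_{r\le\rho\le R}\Lambda(\rho).
\]
Then $1\le\Lambda(r)\le\overline\Lambda(r)<\infty$.

\emph{Step 1.} We claim that
\begin{equation}\label{Eq:gap}
\P(\diam S_\de>4r)\le C\Lambda(r)\,\de r^{-H}.
\end{equation}
We may assume that $s=\de r^{-H}\le1$. When $D\setminus B^*\ne\emptyset$, put $\Delta_B=M(D\cap B)-M(D\setminus B^*)$. If $\diam S_\de>4r$, then $0<\Delta_B\le\de$ for a cube $B$ containing $q^*$. Subtracting $s\psi_B$ from $Z$ lowers $\Delta_B$ by exactly $\de$. So (\ref{Eq:CM}) and the inequality $1-e^{-w}\le w$ give
\[
\P(0<\Delta_B\le\de)=\E\big[1-e^{-s\xi_B-s^2\|\psi_B\|^2/2};\,\Delta_B>0\big]
\le Cs\,\E\big[1+|\xi_B|;\,q^*\in B^*\big].
\]
Summing over $B$ proves (\ref{Eq:gap}).

\emph{Step 2.} Let $\phi_B$ be as in (ii). For $K\ge1$ and $v\ge0$, put $b=5+5N/H$ and $\rho=Kre^{5v/H}$. Suppose first that $\rho\le R$. Let ${\mathcal A}_B$ be the set of functions whose maximum over $D$ is attained in $B^*$ and for which $\diam S_{2br^H}\le4\rho$. By (\ref{Eq:CM}),
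\[
\P\big(\xi(\phi_B)>v,\,Z\in{\mathcal A}_B\big)\le e^{-bv}\,\E\big[e^{b\xi(\phi_B)};Z\in{\mathcal A}_B\big]\le Ce^{-bv}\,\P(Z+b\phi_B\in{\mathcal A}_B).
\]
The maximizer $q^*$ of $Z$ belongs to the set $S_{2br^H}$ of the function $Z+b\phi_B$. Thus the last event forces $\dist(q^*,B^*)\le4\rho$, which can hold for at most $C(\rho/r)^N$ cubes at once. Using (\ref{Eq:gap}) at scale $\rho$ for the event $\{\diam S_{2br^H}>4\rho\}$, and treating $-\phi_B$ in the same way, we obtain
\begin{equation}\label{Eq:rec}
\begin{split}
\sum_B\P\big(q^*\in B^*,\,|\xi(\phi_B)|>v\big)&\le C\,\overline\Lambda(r)(r/\rho)^H+Ce^{-bv}(\rho/r)^N\\
&=C\big(K^{-H}\overline\Lambda(r)+K^N\big)e^{-5v},
\end{split}
\end{equation}
with $C$ independent of $K$. If $\rho>R$, then (\ref{Eq:rec}) still holds, since there are at most $C(\rho/r)^N$ terms and each is at most $Ce^{-bv}$.

Now take $\phi_B=\psi_B$, integrate over $v$, and take the supremum over the scales between $r$ and $R$. This gives
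\[
\overline\Lambda(r)\le2^N+CK^{-H}\overline\Lambda(r)+CK^N.
\]
Choosing $K$ with $CK^{-H}\le1/2$, we see that $\overline\Lambda(r)$ is bounded by a constant. Then (\ref{Eq:gap}) and (\ref{Eq:rec}) yield (i) and (ii).

\emph{Step 3.} Let $J_r$ be the number of cubes of $\B_r$ that meet $S_{r^H}$. If $B$ is one of them, then $Z+2\psi_B$ attains its maximum over $D$ only in $B^*$, and its set $S_{3r^H}$ contains the set $S_{r^H}$ of $Z$. For $r\le\rho\le R$, we use (\ref{Eq:CM}), the Cauchy--Schwarz inequality, (i) and (ii) to get
\[
\begin{split}
\E\big[J_r;\,\diam S_{r^H}>4\rho\big]&\le\sum_B\E\big[e^{2\xi_B};\,q^*\in B^*,\ \diam S_{3r^H}>4\rho\big]\\
&\le\Big(\sum_B\E\big[e^{4\xi_B};q^*\in B^*\big]\Big)^{1/2}\big(C(r/\rho)^H\big)^{1/2}\le C(r/\rho)^{H/2}.
\end{split}
\]
For a suitable constant $C_0$ and any $\rho\ge r$, the inequality $J_r>C_0(\rho/r)^N$ implies both $\rho\le R$ and $\diam S_{r^H}>4\rho$. Hence $\E[J_r;J_r>w]\le Cw^{-H/(2N)}$ for $w\ge C_0$, and so $\E J_r^p\le C$.

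Finally,
\[
V_r\le\sum_{j\ge1}e^{1-j}\,\#\{B\in\B_r:B\cap S_{jr^H}\ne\emptyset\}.
\]
With $\rho=j^{1/H}r$, the $j$th count is at most $Cj^{N/H}J_\rho$ if $\rho\le R$, and at most $Cj^{N/H}$ otherwise. Minkowski's inequality gives (iii). \qed

Theorem \ref{Th:many} rests on two lemmas. In both of them $D$ is an $(n,R)$-set, $Z$ is a $U$-field with $U\supset D^{2R}$, and $\Theta$ is $LR^{-H}$-Lipschitz.

\begin{lemma}\label{Le:W}
For $0<r\le R$ and every Borel function $\chi\ge0$ on $\R$,
\[
\E\big[e^\Theta\,V_r\,\chi(M(D))\big]\le CR^{-H}\,\E e^\Theta\int_\R\chi(a)\,da .
\]
\end{lemma}

\begin{proof}
By conditioning we may assume $U=D^{2R}$. Then $\sigma^2=\sup_q\Var\,Z(q)\le CR^{2H}$ by Lemma \ref{Le:bump}. Let $\phi=\psi_D/\|\psi_D\|$ and $\zeta=\xi(\phi)$. The function $\phi$ equals a constant $\alpha\ge cR^H$ on $D$, and $|\phi(q)|=|\Cov(\zeta,Z(q))|\le\sigma$ everywhere.

The field $Z'=Z-\zeta\phi$ is independent of the standard normal variable $\zeta$. The sum $V_r$ is a function of $Z'$. Moreover $M(D)=\max_DZ'+\alpha\zeta$ and $|\Theta(Z)-\Theta(Z')|\le C|\zeta|$. Since $e^{C|w|-w^2/2}$ is bounded, integration over $\zeta$ gives
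\[
\E\big[e^\Theta\chi(M(D))\,\big|\,Z'\big]\le\frac C\alpha\,e^{\Theta(Z')}\int\chi\le\frac C\alpha\,\E\big[e^\Theta\,\big|\,Z'\big]\int\chi .
\]
It remains to show that $\E[V_re^\Theta]\le C\,\E e^\Theta$. The Gaussian concentration inequality gives
\[
\E e^{b(\Theta-\E\Theta)}\le\exp\big(b^2L^2R^{-2H}\sigma^2/2\big),\qquad b\in\R.
\]
With $b=p/(p-1)$, Jensen's inequality yields $(\E e^{b\Theta})^{1/b}\le C\,\E e^\Theta$. H\"older's inequality and Theorem \ref{Th:one} (iii) finish the proof.
\end{proof}

\begin{lemma}\label{Le:level}
Let $k\ge0$, let ${\bf r}=(r_1,\ldots,r_k)$ be a type, let $a\in\R$, and let $\de>0$ satisfy $\de\le r_i^H$ for all $i$. Denote by $E(D,{\bf r})$ the event that $M(D)\le a$ and $\{q\in D:Z(q)\ge a-\de\}$ contains a set $F$ of type $\bf r$. Then
\begin{equation}\label{Eq:level}
\E\big[e^\Theta;E(D,{\bf r})\big]\le C\,\E e^\Theta\,\frac\de{R^H}\prod_{i=1}^k\frac\de{(r_i\wedge R)^H}.
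\end{equation}
\end{lemma}

\begin{proof}
We use induction on $k$, for all $n$ and $L$ at once. Since $V_R\ge1$, the case $k=0$ follows from Lemma \ref{Le:W} with $\chi={\bf 1}_{[a-\de,a]}$. Let $k\ge1$.

\emph{Case 1: $r_1\ge R$.} Deleting a longest edge of the minimal spanning tree splits $F$ into two sets $F'$ and $F''$. By minimality, $\dist(F',F'')\ge R$, and the two subtrees are minimal spanning trees of $F'$ and $F''$. Their types ${\bf r}'$ and ${\bf r}''$ partition $(r_2,\ldots,r_k)$.

Put $\rho=R/10$. For each point of $F'$ choose a cube of $\B_\rho$ containing it, and let $D'$ be the part of $D$ in these cubes. Define $D''$ likewise. Then $D'$ and $D''$ are $(k,\rho)$-sets at distance at least $8\rho$, and both $E(D',{\bf r}')$ and $E(D'',{\bf r}'')$ occur. The number of possible quadruples $(D',D'',{\bf r}',{\bf r}'')$ is bounded by a constant. Fix one of them.

Condition $Z$ so that it becomes a $(D')^{2\rho}$-field. This freezes the event $E(D'',{\bf r}'')$. As $\Theta$ is $L\rho^{-H}$-Lipschitz, we may apply the induction hypothesis at scale $\rho$, first conditionally to $D'$ and then to $D''$. We obtain
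\[
\E\big[e^\Theta;E(D',{\bf r}')\cap E(D'',{\bf r}'')\big]\le C\,\E e^\Theta\Big(\frac\de{\rho^H}\Big)^2\prod_{i=2}^k\frac\de{(r_i\wedge\rho)^H}.
\]
This gives (\ref{Eq:level}).

\emph{Case 2: $r_1<R$.} Write $r=r_1$. All edges are shorter than $2r$, so $\diam F\le2kr$. For $B\in\B_r(D)$, define
\[
D_B=D\cap(4k+1)B,\qquad
\Theta_B=\Theta-\frac{|M(D)-a|+M(D)-M(D\cap B)}{r^H}.
\]
Then $D_B$ is a $((4k+1)^N,r)$-set and $\Theta_B$ is $(L+3)r^{-H}$-Lipschitz. On $E(D,{\bf r})$, take a cube $B$ that meets $F$. Then $E(D_B,{\bf r})$ occurs, and $\Theta\le\Theta_B+2$ because $\de\le r^H$. Case 1 at scale $r$ now yields
\[
\E\big[e^\Theta;E(D,{\bf r})\big]\le e^2\sum_B\E\big[e^{\Theta_B};E(D_B,{\bf r})\big]
\le C\frac\de{r^H}\Big(\prod_{i=1}^k\frac\de{r_i^H}\Big)\sum_B\E e^{\Theta_B}.
\]
By Lemma \ref{Le:W},
\[
\sum_B\E e^{\Theta_B}=\E\big[e^\Theta V_r\,e^{-|M(D)-a|/r^H}\big]\le C(r/R)^H\,\E e^\Theta .
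\]
This proves (\ref{Eq:level}) and completes the induction.
\end{proof}

\proofof{Theorem \ref{Th:many}}

Let $E$ be the event in (\ref{Eq:many}), and let $E_a$ be the event of Lemma \ref{Le:level} with $2\de$ in place of $\de$. On $E$, the event $E_a$ occurs for every $a\in[M(D),M(D)+\de]$. Hence
\[
\de\,{\bf 1}_E\le e\int_\R e^{-|M(D)-a|}\,{\bf 1}_{E_a}\,da .
\]
Multiply by $e^\Theta$, take expectations, and apply Lemma \ref{Le:level} with $R=1$ to the functional $\Theta-|M(D)-a|$. Since $\int e^{-|M(D)-a|}da=2$, we obtain (\ref{Eq:many}).

The bound (\ref{Eq:sep}) is trivial unless $2\de\le(\ell/2)^H$. In that case take $\Theta=0$ and sum (\ref{Eq:many}) over the types with $r_k\ge\ell/2$. \qed

In the remaining proofs, the results of Section 3 are applied to $Z_x$ conditionally on $G$. Their constants depend on neither $x$ nor $G$. We will often use that $Z_{x+y}(q)-Z_x(q)-\l y,q\r$ does not depend on $q$. We write $\Gamma(A)=\bigcup_{x\in A}\Gamma(x)$.

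\begin{lemma}\label{Le:cover}
Let $I=[-T,T]^N$, and let $\beta>1$ satisfy $\beta(H-1)<1$. There is an integer $n_0$ with the following property. Almost surely, for all small $s\in\{2^{-i}:i\ge1\}$ and all $A\in\B_s(I)$, the set $\Gamma(A)\cap I$ can be covered by $n_0$ cubes of side $s^\beta$.
\end{lemma}

\begin{proof}
Choose $H'$ with $\max\{H,1\}<H'<1+1/\beta$. Put $a_0=0$ and $a_{j+1}=(1+a_j)/H'$. Then $a_j$ increases to $1/(H'-1)>\beta$, so $a_J\ge\beta$ for some $J$. Let $\ell_j=s^{a_j}$ and $\de_j=Ns\ell_j$. Then
\[
\de_j\ell_{j+1}^{-H}=N\ell_{j+1}^{H'-H}\le Ns^{1-H/H'}.
\]

Consider the triples $(j,A,B)$ with $0\le j<J$, $A\in\B_s(I)$ and $B\in\B_{\ell_j}(I)$. There are at most $Cs^{-N(1+a_J)}$ of them. If $x$ is the center of $A$, then $\Gamma(A)\cap B$ lies in the set $S_{\de_j}(B)$ of $Z_x$. Take $k$ so large that $k(1-H/H')>N(1+a_J)$. By (\ref{Eq:sep}) and the Borel--Cantelli lemma, almost surely for all small $s$, none of these sets contains $k+1$ points at mutual distances at least $\ell_{j+1}$. Each $\Gamma(A)\cap B$ is then covered by $3^Nk$ cubes of $\B_{\ell_{j+1}}$. Starting from $\B_1(I)$ and iterating $J$ times, we obtain the claim with $n_0=(3^Nk)^J\,\#\B_1(I)$.
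\end{proof}

\proofof{Theorem \ref{Th:dim}}

By Lemma \ref{Le:cover}, $\Gamma(I)\cap I$ has upper box dimension at most $N/\beta$. These sets exhaust ${\mathcal R}_1$ as $T\to\infty$. Optimizing over $\beta$ gives $\dim_{\rm P}{\mathcal R}_1\le N\max\{H-1,0\}$ almost surely, and the same holds at all rational times. If $q\in\Gamma_t(x)$ and $t'<t$, then expanding the squares shows that $q\in\Gamma_{t'}(q+(x-q)t'/t)$. So ${\mathcal R}_t$ decreases in $t$, and the upper bound holds for all $t>0$.

Let $H>1$. If $q\in\Gamma_t(x)$, then $x=q-t\nabla X(q)$. Hence $q\mapsto q-t\nabla X(q)$ maps ${\mathcal R}_t$ onto $\R^N$. This map is locally H\"older continuous of every order $\alpha<H-1$, so $\dim_{\rm H}{\mathcal R}_t\ge N\alpha$ for every such $\alpha$. \qed

\proofof{Theorem \ref{Th:atom}}

Fix $I=[-T,T]^N$, $\eta\in(0,1]$ and $k\ge0$. Let $\Sigma_k$ be the set of $x\in I$ such that $\Gamma(x)\subset I$ and $\Gamma(x)$ contains $k+1$ points at mutual distances at least $\eta$. Let $K_s$ be the number of cubes in $\B_s(I)$ such that, with $x$ the center, the set $S_{NTs}(I)$ of $Z_x$ contains $k+1$ such points. Every cube of $\B_s$ that meets $\Sigma_k$ is counted by $K_s$. By (\ref{Eq:sep}), or trivially if $k=0$, we have $\E K_s\le Cs^{k-N}$. Fatou's lemma gives, along $s=2^{-i}$,
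\begin{equation}\label{Eq:Ks}
\liminf_{s\to0}s^{N-k}K_s<\infty\qquad\hbox{a.s.}
\end{equation}
Therefore $\Sigma_{N+1}$ is empty and $\Sigma_N$ is finite. Letting $T\to\infty$ and $\eta\to0$ proves (i). It also shows that $\#\Gamma(x)=N+1$ for only countably many $x$.

Now let $k<N$, and take $\beta$ and $n_0$ as in Lemma \ref{Le:cover}. The convex hull of $k+1$ cubes of side $s^\beta$ that meet $I$ lies within distance $s^\beta$ of a bounded part of a $k$-dimensional plane. So its volume is at most $Cs^{\beta(N-k)}$. Hence the union of the cells of all $x\in\Sigma_k$ with $\#\Gamma(x)=k+1$ has outer measure at most
\[
CK_s\,n_0^{k+1}s^{\beta(N-k)}
\]
for all small $s=2^{-i}$. Since $\beta>1$, (\ref{Eq:Ks}) shows that this union is null. Thus almost every point lies in one of the countably many cells with $\#\Gamma(x)=N+1$. Discarding those of volume zero gives (ii). \qed

\proofof{Proposition \ref{Pr:erg}}

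The family of sets $\{\Gamma(x):x\in\R^N\}$ is unchanged when an affine function is added to $X$. So it is a translation equivariant function of the stationary Gaussian field $(Y,\nabla^2G)$. This field is mixing, since its covariances tend to zero by the Riemann--Lebesgue lemma.

Let $P(T)$ count the pairs $(x,q)$ with $\mu\{x\}\in J$ and $q\in\Gamma(x)\cap[-T,T)^N$. The multiparameter ergodic theorem for nonnegative variables gives $P(T)/(2T)^N\to(N+1)\Pi(J)$ almost surely. By (\ref{Eq:sub}) and Theorem \ref{Th:atom} (i), for each $\ep>0$ and all large $T$ the number of nodes in question lies between $P((1-\ep)T)/(N+1)$ and $P((1+\ep)T)/(N+1)$. The result follows. \qed

\proofof{the upper bound in Theorem \ref{Th:mass}}

Let $A_0=[0,1]^N$. Fix $A_1,\ldots,A_N\in\B_1$ and a type ${\bf r}=(r_1,\ldots,r_N)$, and put $D=\bigcup_{j=0}^NA_j$. Let $\mathcal N$ be the set of nodes $x$ such that $\Gamma(x)$ has type $\bf r$ and can be listed as $q_0,\ldots,q_N$ with $q_j\in A_j$. Define
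\[
\Theta(z)=-\sum_{j=0}^N\Big(\sup_{\R^N}z-\max_{A_j}z\Big),
\]
with $\Theta(z)=0$ if $z$ is unbounded above. This functional is $(2N+2)$-Lipschitz. Let $O_\de$ be the set of $x$ such that $\Theta(Z_x)\ge-(N+1)\de$ and the set $S_\de(D)$ of $Z_x$ contains a set of type $\bf r$.

For $x\in\mathcal N$, the parallelepiped
\[
\big\{x+y:\ |\l y,q_j-q_0\r|\le\de/4,\ 1\le j\le N\big\}
\]
has volume $(\de/2)^N/(N!\,\mu\{x\})$. On it, (\ref{Eq:exp}) gives
\[
\max Z_{x+y}-Z_{x+y}(q_j)=\max_i\l y,q_i-q_j\r+o(|y|)\le\de/2+o(\de).
\]
So it lies in $O_\de$ for small $\de$. For any finite subset of $\mathcal N$ these parallelepipeds are eventually disjoint. Hence
\[
\sum_{x\in\mathcal N}\frac1{\mu\{x\}}\le C\liminf_{\de\to0}\de^{-N}\vol(O_\de).
\]
By Fatou's lemma, Fubini's theorem and Theorem \ref{Th:many},
\begin{equation}\label{Eq:type}
\E\sum_{x\in\mathcal N}\frac1{\mu\{x\}}\le C\,(r_1\cdots r_N)^{-H}\int_{\R^N}\E e^{\Theta(Z_x)}dx .
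\end{equation}

Let $d=\diam D\ge1$. The volume of a simplex is at most the product of the Euclidean edge lengths of any spanning tree of its vertices. So a node in $\mathcal N$ can have mass at least $m$ only if $r_1\cdots r_N\ge w:=m(2\sqrt Nd)^{-N}$. For $m\le1/2$, the sum of $(r_1\cdots r_N)^{-H}$ over these types is at most
\[
\sum_{0\le j\le\log_2(1/w)}(j+1)^{N-1}2^{jH}\le Cd^{\,3N}m^{-H}\Big(\log\frac1m\Big)^{N-1}.
\]
Every node with mass in $[m,2m]$ satisfies $1\le2m/\mu\{x\}$. Therefore (\ref{Eq:Pi}) and (\ref{Eq:type}) give
\[
\Pi([m,2m])\le Cm^{1-H}\Big(\log\frac1m\Big)^{N-1}\,\E\int_{\R^N}\sum_{A_1,\ldots,A_N}d^{\,3N}e^{\Theta(Z_x)}\,dx .
\]

It remains to check that the expectation is finite. Put $\Delta_x(A)=\max Z_x-\max_AZ_x\ge0$ and $\Xi=\Xi_{1/48}$. By (\ref{Eq:loc}),
\[
\Delta_x(A_0)\ge\tfrac1{16}|x|^2-2\Xi-C,\qquad\Delta_x(A)\ge\tfrac18\dist(0,A)^2-|x|^2-2\Xi .
\]
The second inequality implies
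\[
\sum_{A\in\B_1}(1+\dist(0,A))^{3N}e^{-\Delta_x(A)}\le C(1+|x|^2+\Xi)^{2N}.
\]
Since $d\le C\prod_{j=1}^N(1+\dist(0,A_j))$, the integral is at most
\[
C\int_{\R^N}e^{-\Delta_x(A_0)}(1+|x|^2+\Xi)^{2N^2}dx\le C(1+\Xi)^{2N^2+N/2}.
\]
This has finite mean by Proposition \ref{Pr:dec}. \qed

For the lower bound we need to know that the field does not fall away from its maximum too quickly. Recall the notation (\ref{Eq:box}).

\begin{lemma}\label{Le:depth}
Let $q^*$ be the maximizer of $Z_x$ on $I=[-T,T]^N$. If $y=re_i$ with $0<r\le1$, then $\E|\Box_yZ_x(q^*)|\le Cr^H$, where $C$ does not depend on $x$ or $r$.
\end{lemma}

\begin{proof}
We first show that the fourth difference $F=\Box_y^2Y$ satisfies
\begin{equation}\label{Eq:four}
\E|F(q^*)|\le Cr^H.
\end{equation}
Let $\pi_j(q)$ be the center of the half-open grid cube of side $2^{-j}r$ containing $q$. Put $\eta_0(q)=F(\pi_0(q))$ and $\eta_j(q)=F(\pi_j(q))-F(\pi_{j-1}(q))$ for $j\ge1$, so that $F=\sum_j\eta_j$. The operator $\Box_y^2$ has symbol $(2-2\cos\l y,\la\r)^2\le C\min\{1,r|\la|\}^4$. Using $|e^{i\theta}-1|\le2|\theta|^{H/2}$ and $f_0\le c_2|\la|^{-N-2H}$ in the spectral integrals, we find for all $p$ and $q$ that
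\[
\Var\,\eta_j(q)\le Cr^{2H}2^{-jH},\qquad|\Cov(\eta_j(q),Y(p))|\le Cr^{2H}2^{-jH/2}.
\]
Hence, for a suitable constant $C_1$, we have $\eta_j(q)=C_1r^H2^{-jH/2}\xi(\phi)$ with $\|\phi\|\le1$ and $|\phi|\le r^H$. As $q$ ranges over one cube of $\B_r$, at most $(2^j+1)^N$ functions $\phi$ occur. Theorem \ref{Th:one} (ii) therefore gives
\[
\P\big(|\eta_j(q^*)|>C_1r^H2^{-jH/2}v\big)\le C2^{jN}e^{-5v}.
\]
So $\E|\eta_j(q^*)|\le C(j+1)2^{-jH/2}r^H$, and (\ref{Eq:four}) follows by summation.

Choose $J\ge0$ with $1/2<2^Jr\le1$. Iterating the identity $4\Box_y=\Box_{2y}+\Box_y^2$ gives
\[
\Box_y=4^{-J}\Box_{2^Jy}+\sum_{j=0}^{J-1}4^{-j-1}\Box_{2^jy}^2 .
\]
By (\ref{Eq:four}) and the assumption $H<2$,
\[
\E|\Box_yY(q^*)|\le Cr^2\,\E\sup_{[-T-1,T+1]^N}|Y|+C\sum_{j\ge0}4^{-j}(2^jr)^H\le Cr^H.
\]
The smooth function $Z_x-Y$ contributes at most $Cr^2$ to the expectation.
\end{proof}

\proofof{the lower bound in Theorem \ref{Th:mass}}

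We start from a typical maximizer, raise $N$ bumps near it until they almost tie with it, and then move $x$ to make the tie exact.

\emph{Step 1: the cubes.} Fix $\kappa>0$ so small that $5N\kappa\le1/4$ and that every $N\times N$ matrix whose entries are within $5\kappa$ of those of the identity has determinant in $[2^{-1/2},2^{1/2}]$. Let $r_1,\ldots,r_{N-1}$ be any powers of $2$ in $[m^{1/(2N)},1]$, and define $r_N$ by
\[
r_1\cdots r_N=\sqrt2\,N!\,m .
\]
For small $m$ there are at least $c(\log1/m)^{N-1}$ such sequences, and $r_N\le r_i\le1$ for all $i$. Fix one of them. The constants below do not depend on this choice or on $m$.

By (\ref{Eq:loc}) we can fix an integer $T$ such that the event $\Omega_0=\{\Gamma([0,1]^N)\subset I\}$, where $I=[-T,T]^N$, has probability at least $3/4$. For $B\in\B_{\kappa r_N}(I)$ with center $z_B$, choose $B_i\in\B_{\kappa r_i}$ containing $z_B+r_ie_i$, and put
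\[
Q_0=2B,\qquad Q_i=6B_i,\qquad\psi_i=\psi_{3B_i}\qquad(1\le i\le N).
\]
Then $B+r_ie_i\subset3B_i$, the function $\psi_i$ is supported in $Q_i$, and
\begin{equation}\label{Eq:shape}
|p-q-r_ie_i|_\infty\le5\kappa r_i\qquad\hbox{for }p\in Q_i,\ q\in Q_0 .
\end{equation}
It follows that $Q_0,\ldots,Q_N$ are disjoint, and that every simplex with one vertex in each of them has volume in $[m,2m]$. Let ${\mathcal E}_B$ be the event that some $\Gamma(x)$ meets all of these cubes. By Theorem \ref{Th:atom} (i), such an $x$ is almost surely a node with mass in $[m,2m]$.

\emph{Step 2: a typical maximizer.} For $x\in[0,1]^N$, let ${\mathcal G}_B(x)$ be the event that $Z_x$ has a unique maximizer on $\R^N$, that it lies in $B$, and that
\[
|\xi(\psi_i)|\le K,\qquad\max_{3B_i}Z_x\ge\max Z_x-Kr_i^H\qquad(1\le i\le N).
\]
We claim that, for a sufficiently large constant $K$,
\begin{equation}\label{Eq:good}
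\sum_B\P({\mathcal G}_B(x))\ge\tfrac12 .
\end{equation}
Let $q^*$ be the maximizer of $Z_x$ on $I$, and take $B\ni q^*$. On $\Omega_0$ the point $q^*$ is the unique global maximizer, so
\[
Z_x(q^*)-Z_x(q^*+r_ie_i)\le\Box_{r_ie_i}Z_x(q^*).
\]
By Lemma \ref{Le:depth}, the right side exceeds $Kr_i^H$ with probability at most $C/K$. Given a cube of $\B_{r_i}$ containing $q^*$, there are at most $C$ possibilities for $B_i$. So Theorem \ref{Th:one} (ii) at scale $r_i$ shows that $|\xi(\psi_i)|>K$ with probability at most $Ce^{-5K}$. This proves (\ref{Eq:good}).

\emph{Step 3: creating an approximate tie.} Fix $B$, and put $\Psi_i(z)=\max_{Q_i}z-\max_{Q_0}z$. Let ${\mathcal A}_\de$ be the set of functions $z$ such that $|\Psi_i(z)|\le\de$ for $1\le i\le N$ and
\begin{equation}\label{Eq:margin}
z(q)\le\max_{Q_0}z-\sqrt\de\,(1+|q|)\qquad\hbox{for all }q\notin Q_0\cup\cdots\cup Q_N .
\end{equation}
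Let ${\mathcal G}_{B,\de}(x)$ be the part of ${\mathcal G}_B(x)$ on which $Z_x$ satisfies (\ref{Eq:margin}). On ${\mathcal G}_B(x)$ the unique maximizer is interior to $Q_0$, and $Z_x(q)/|q|\to-\infty$. So these events increase to ${\mathcal G}_B(x)$ as $\de\downarrow0$.

Put $K'=K(3\kappa)^{-H}$ and $\phi_s=\sum_is_i\psi_i$ for $s\in[0,K']^N$. On ${\mathcal G}_{B,\de}(x)$, every $Z_x+\phi_s$ satisfies (\ref{Eq:margin}). The quantity $\Psi_i(Z_x+\phi_s)$ depends only on $s_i$ and is Lipschitz in $s_i$ with constant $r_i^H$. It is nonpositive at $s_i=0$ and nonnegative at $s_i=K'$. So, for small $\de$, on this event
\[
\vol\{s\in[0,K']^N:Z_x+\phi_s\in{\mathcal A}_\de\}\ge\de^N(r_1\cdots r_N)^{-H}.
\]
On the other hand, (\ref{Eq:CM}) gives for each $s$
\[
\P(Z_x\in{\mathcal A}_\de)=\E\big[e^{-\xi(\phi_s)-\|\phi_s\|^2/2};\,Z_x+\phi_s\in{\mathcal A}_\de\big]
\ge c\,\P\big({\mathcal G}_{B,\de}(x),\ Z_x+\phi_s\in{\mathcal A}_\de\big).
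\]
Averaging over $s$, we obtain
\begin{equation}\label{Eq:near}
\P(Z_x\in{\mathcal A}_\de)\ge c\,\de^N(r_1\cdots r_N)^{-H}\,\P({\mathcal G}_{B,\de}(x)).
\end{equation}

\emph{Step 4: making the tie exact.} By (\ref{Eq:shape}), for all $x$ and $y$,
\[
|\Psi_i(Z_{x+y})-\Psi_i(Z_x)-r_iy_i|\le5N\kappa\,r_i|y|_\infty\le\tfrac14r_i|y|_\infty .
\]
So the map $x\mapsto(\Psi_i(Z_x)/r_i)_{1\le i\le N}$ is the identity plus a contraction. It is a bijection of $\R^N$, and its inverse is Lipschitz with constant at most $2$. Let $x_0$ be its zero.

If $Z_x\in{\mathcal A}_\de$, then $|x-x_0|_\infty\le2\de/r_N$. Passing from $x$ to $x_0$ changes $Z_x(q)-\max_{Q_0}Z_x$ by at most $C\de r_N^{-1}(1+|q|)$. Once $C\de/r_N\le\sqrt\de$, (\ref{Eq:margin}) shows that the common maximum of $Z_{x_0}$ over $Q_0,\ldots,Q_N$ is its global maximum. Then ${\mathcal E}_B$ occurs. Together with the Lipschitz bound for the inverse, this gives
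\[
\vol\{x:Z_x\in{\mathcal A}_\de\}\le\frac{C\de^N}{r_1\cdots r_N}\,{\bf 1}_{{\mathcal E}_B}.
\]
Take expectations, use (\ref{Eq:near}), and let $\de\to0$. We find
\[
\P({\mathcal E}_B)\ge c\,(r_1\cdots r_N)^{1-H}\int_{[0,1]^N}\P({\mathcal G}_B(x))\,dx .
\]
By (\ref{Eq:good}), $\sum_B\P({\mathcal E}_B)\ge cm^{1-H}$.

Finally we sum over the sequences $(r_1,\ldots,r_N)$. By (\ref{Eq:shape}), a node together with an ordering of its vertices determines the sequence, and it determines $B$ up to $3^N$ choices. So each node is counted at most $3^N(N+1)!$ times. Each has a vertex in $[-T-1,T+1)^N$. By the stationarity noted in the proof of Proposition \ref{Pr:erg}, the expected number of nodes with mass in $[m,2m]$ and a vertex in this set is at most $(N+1)(2T+2)^N\Pi([m,2m])$. The lower bound in (\ref{Eq:mass}) follows. \qed

\proofof{Corollary \ref{Co:cum}}

The cells have disjoint interiors, so (\ref{Eq:sub}) and Proposition \ref{Pr:erg} give $\Pi([m_0,\infty))\le1/m_0$. Summing (\ref{Eq:mass}) over dyadic intervals proves (i), (ii), and the finiteness of $\Pi$ in (iii).

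Let $H<1$. By (\ref{Eq:Pi}) and stationarity, almost surely only finitely many nodes have a vertex in any bounded set. By (\ref{Eq:loc}), the nodes and their cells then form locally finite families. The union of these cells is closed and has full measure, so it is $\R^N$.

Let $q\in\Gamma(x')$ be a regular point. Write $q=\sum_j\theta_jq_j$ as a convex combination of the vertices of a node $x$. Then $Z_{x'}(q)\ge\sum_j\theta_jZ_{x'}(q_j)$. Since $Z_x-Z_{x'}$ is affine, the same inequality holds for $Z_x$, and hence $q\in\Gamma(x)$. So every regular point is a vertex of a node, and ${\mathcal R}_1$ is locally finite. \qed

\end{document}
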